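# The random interchange process on the square lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the interchange process on $\mathbb Z^2$ at time $\beta$. We prove that the logarithm of the length of the cycle of the origin, divided by $4\pi\beta$, becomes uniform on $[0,1]$ as $\beta\to\infty$. In particular, the density of infinite cycles tends to zero.

## 1. Introduction

Give each edge of a graph a Poisson clock, and exchange the particles at its ends whenever it rings. Tóth's conjecture [16] says that on $\mathbb Z^d$ the resulting permutation has infinite cycles at large times if $d\ge3$, and never if $d=2$.

Long cycles have been found on trees [2, 9] and complete graphs [15, 4]. Kotecký, Miłoś and Ueltschi [10] treated the hypercube as a step towards the lattice, and Elboim and Sly [6] proved the conjecture for $d\ge5$. In the plane, finiteness seems to be known only up to times slightly beyond the percolation threshold [11].

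With the weight $2^{\#\text{cycles}}$ the model represents the quantum Heisenberg ferromagnet. The Mermin–Wagner theorem then applies in the plane [17], and order for $d\ge3$ has been announced in [14]. Without the weight, the positivity behind the Mermin–Wagner argument is missing. Field theory nevertheless predicts that planar cycles close on an exponentially large scale [3, 13].

We identify this scale, its constant, and the law of the cycle length on it. This gives an asymptotic form of the planar conjecture: the probability of an infinite cycle tends to $0$ at large times. We do not prove that it vanishes at a fixed large time.

The proof is an induction on scales, as in [6]. Its main tool is different. Given the cycles that avoid a random set of vertices, connection probabilities are Green functions of a random walk. This is a form of the BEST theorem, related to the use of hook representations in [1]. We homogenize that walk by Widman's hole filling and a variance bound in the manner of [12]. As in [15, 4, 10], we also use that a random transposition rarely cuts off a short cycle.

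## 2. Setting and results

Each edge of $\mathbb Z^2$ rings at rate $1$. Let $\pi$ be the permutation at time $\beta$, and $C$ its cycle through the origin.

**Theorem 2.1.** *Let $U$ be uniform on $[0,1]$. As $\beta\to\infty$,*
$$\Bigl(\frac{\log|C|}{4\pi\beta},\ \frac{\log(1+\operatorname{diam}C)}{2\pi\beta}\Bigr)\Longrightarrow(U,U).$$
*In particular, $\mathbb P(|C|=\infty)\to0$.*

A free particle is back at the origin at time $k\beta$ with probability about $1/(4\pi\beta k)$. The theorem says that, on the logarithmic scale, $\mathbb P(|C|=k)$ follows this formula until all the mass is used up.

Here is the planar counterpart of the main estimate of [10]. Let $V(n)$ be the set of vertices in cycles longer than $n$.

**Corollary 2.2.** *On a square torus with $N$ vertices, let $\beta\to\infty$ with $\log N/(4\pi\beta)\to s\in(0,\infty)$. Then $\mathbb E|V(N^a)|/N\to(1-as)_+$ for all $a\in(0,1)$.*

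Both statements are proved in Section 3.9.

## 3. Closing of long cycles

Put $L=\log\beta$ and $M=\exp(L^K)$, where $K$ is a large absolute constant fixed in Section 3.6. We use the following conventions.

- $X\lesssim Y$ means $X\le L^CY$, where $C$ may depend on $K$.
- $\Lambda$ denotes a power of $L$ whose exponent does **not** depend on $K$.
- $\rho$ denotes a distance $\lesssim1$, enlarged finitely many times.
- A quantity is *negligible* if it is $O(M^{-n})$ for all $n$. An event holds with overwhelming probability (*w.o.p.*) if its failure probability is negligible.

Union bounds over $M^{O(1)}$ such events are implicit, and negligible errors are not displayed.

### 3.1. Pins and the flow

Declare each vertex a *pin* independently with probability $\lambda$. View cycles as curves in $\mathbb Z^2\times(\mathbb R/\beta\mathbb Z)$, with pins at time $0$. A *strand* runs from a pin to the next one. A *piece* is a strand or an unpinned cycle.

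For a finite set $A$, let $m_A(\lambda)$ be the probability that, for each $x\in A$, the orbit $\pi(x),\pi^2(x),\dots$ meets a pin before it meets $A$. Write $m$ when $A$ is a point, and $\kappa$ when $A$ is a pair of neighbours. Let
$$\Sigma(\lambda)=\frac1{4\,\text{area}}\ \mathbb E\sum_{\text{strands}}|\text{end}-\text{start}|^2,$$
computed on a torus specified below.

Put $T=\beta/\lambda$, and tile the plane by *cells* whose side is the odd integer nearest to $\sqrt T$. A cell has about $\beta$ pins, and distances are measured in cells. The *contact* of two paths is the time they spend at neighbouring vertices. Two strands are *partners* if their contact is at least $T/(\beta L^{10})$.

Call $\lambda$ *good* if
$$\mathbb P\bigl(L^{-200}\le\lambda|C|\le\beta^2\bigr)\le\beta^{-0.9},\tag{3.1}$$
and if one can assign to each cell $x$ a family $\mathcal H_x$ of strands, by a rule of range $L^3$ respecting the lattice symmetries, so that the following hold with probability at least $1-\beta^{-10}$.

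- **(G1)** The cell $x$ has at most $2\beta$ pins. Each piece meeting $x$ has diameter at most $L^2$, duration at most $L^2T$, and at most $L^3T$ jumps.
- **(G2)** $\mathcal H_x$ has at most $L^5\beta$ strands, all within $3L^2$ of $x$. The Laplacian of its partner graph has spectral gap at least $\beta/L^{100}$. It shares at least $\beta/L^3$ strands with each adjacent family.
- **(G3)** Any $L^5$ distinct consecutive strands, the first of which meets $x$, include a member of some family.

The *window* of $\lambda_*$ is $[\lambda_*M^{-3},\lambda_*M^{-1}]$. We study it on a torus whose side is $\lceil M^{10}\rceil$ cells of $\lambda_*$.

**Proposition 3.1.** *Fix $c_0>0$ and let $\beta\to\infty$.*

*(a) In the window of $1$, the quantities $m$, $\kappa$ and $\Sigma/\beta$ are $1+o(1)$. The density $M^{-2}$ is good.*

*(b) Let $\lambda_*\le M^{-2}$ be good, and let $m,\kappa,\Sigma/\beta\in[c_0,2]$ at $\lambda_*/M$. Then $\lambda_*M^{-2}$ is good, and uniformly in the window*
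$$\lambda m'=\frac{(1+o(1))\,m}{4\pi\Sigma},\qquad\lambda\kappa'=\frac{(4+o(1))\,\kappa}{4\pi\Sigma},\qquad\lambda\Sigma'=\frac{1+o(1)}{4\pi}.\tag{3.2}$$

In Sections 3.2–3.7, cells are those of $\lambda_*$, and $\ell=\ell(\lambda)=\max(1,\sqrt{\lambda_*/\lambda})$.

### 3.2. Strands versus random walk

Put Poisson *switches* on each edge with intensity $1/\vartheta$, and open each with probability $\vartheta$. The open switches are the transpositions. We take $\vartheta$ so small, given all other parameters, that w.o.p. sums over switches agree with time integrals up to negligible errors.

Switches cut the vertex lines into directed *arcs*. A switch matches its two incoming arcs to its two outgoing arcs. We also cut the line of each vertex $u$ at time $0$ into arcs $u^-,u^+$, which are joined unless $u$ is pinned. A *cut* is an extra deterministic pin.

Condition on any information under which switches and pins remain independent. Reveal and remove all unpinned cycles. We may then explore further paths and remove them. Each starts at a pin or cut, or else ends at a pin. Its beginning leaves a *sink*, and its end, the *tip*, is a *source*. We may also reveal other switches adaptively.

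Call the remaining arcs a *network*. Let $P$ be the chain on it that follows revealed switches, samples unrevealed ones afresh from their prior law, and is killed with probability $\lambda$ at each $u^-$. Put $G=(I-P)^{-1}$. Both $P$ and its transpose, the backward chain, are substochastic.

**Lemma 3.2.** *Given the revealed information, the strand continuing from a source $e$ contains the arc $b$ with probability $G(e,b)$. The strand through $b$ starts at an unrevealed pin at $u$ with probability $\lambda G(u^+,b)$.*

*Proof.* The unrevealed variables have their product law, conditioned on the absence of unpinned cycles. Let $\Pi$ be the successor matrix of the arcs. Each variable changes $\Pi$ by a fixed matrix of rank one, so all minors of $I-\Pi$ are multi-affine. Their product expectations are therefore the minors of $I-P$.

Now $\det(I-\Pi)$ is the indicator that there is no unpinned cycle. For a source $e$, the entry $(e,b)$ of the adjugate is that indicator times $1\{e\text{ leads to }b\}$. Cramer's rule gives the first claim. The second follows because row $u^+$ of the adjugate does not depend on whether $u$ is pinned. ∎

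We often use *Khasminskii's bound*. Suppose that, until some stopping time, the increments and the conditional expected remainder of an increasing process are at most $a$. Then its stopped value exceeds $ta$ with probability at most $2e^{-ct}$.

### 3.3. Frames

A frame specifies the initial conditioning and a set of *hubs* at which the chain is observed.

**The first frame** ($\lambda_*=1$). We condition only on the positions of the switches. The hubs are the vertices. When an exploration touches the one-period trajectory of a hub, we *peel* it: we reveal the whole trajectory, and the vertex ceases to be a hub.

**The frame of a good $\lambda_*$.** Take a configuration $\omega'$ with its own pins of density $\lambda_*$. Obtain the true configuration $\omega$ by resampling each switch with probability $L^{-1000}/T$, where $T=\beta/\lambda_*$. The pins of $\omega$ are independent of all this. A *flip* is a switch where $\omega\ne\omega'$.

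A *segment* is a strand of $\omega'$ in a family $\mathcal H_x$ such that (G1) and (G2) hold within $L^3$ of $x$. It is located at its first vertex. By (G2) it has at least $L^{-200}/\lambda_*$ vertices. Between any two partner segments, choose at random a set of closed switches representing contact $T/(\beta L^{11})$. Reveal all switches not so chosen.

To *peel* a segment is to reveal its switches and to peel, recursively, all segments joined to it by flips. Peel the segments carrying a revealed flip, and call the others *active*. The *background* is $\omega$ on the switches revealed so far and $\omega'$ elsewhere. Given the background, the remaining flips are independent. Their total intensity lies in $[1/(\Lambda\beta),1/\beta]$ for each pair of active partners, and is at most $L^{-900}$ on each segment.

Let $\Lambda_0=L^{2000}$. An active segment is *free* if the background path from it covers, within distance $\Lambda_0$, distinct active segments of total intensity at least $L/10$. *Keep* a cell if, within distance $L\Lambda_0$, (G1) and (G2) hold and at most $\beta^{1/2}$ active segments are not free. Then discard components of kept cells of diameter below $L^{2K}$.

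Peel all segments outside the families of kept cells. The remaining segments are the hubs, each identified with its first arc. This is the network $N_0$. Whenever a path is removed, we peel the hubs that it touches.

**Lemma 3.3.** *With probability at least $1-\beta^{-1/5}$ a given cell is* typical*: all cells within distance $\Lambda$ are kept, and every $\omega$-path there of diameter $L^{10}$ contains a segment without flips. Moreover, w.o.p.:*

1. *Every $\omega$-path of diameter $\rho$ contains a hub without flips. Every cell is within $\rho$ of a kept cell. Kept cells at distance $\lesssim1$ are joined by $\lesssim1$ kept cells.*
2. *At most $\beta/L^{900}$ segments of each family carry flips.*
3. *A set of active segments with flips, connected through flips or background succession, has size $\lesssim1$.*

*Proof.* Item 2 is a Chernoff bound, and item 3 follows by comparison with a subcritical branching process. By item 2, each active segment retains intensity at least $1/\Lambda$.

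Where (G1) holds, join two flips if they lie on a common piece or within $2L^5$ consecutive strands of $\omega'$. This graph is subcritical too. Its components near a given cell have at most $L^2$ flips, except with probability $\beta^{-9}$. A path uses each flip at most twice. Hence an $\omega$-path of diameter $L^{10}$ contains $L^5$ consecutive strands without flips, and (G3) applies.

Suppose that an active segment is not free. With conditional probability at least $\beta^{-0.11}$, its true path follows the background until it closes or travels distance $\Lambda_0$. The second alternative violates the property just proved. The first gives a cycle counted by (3.1). So the expected number of such segments per cell is $O(\beta^{0.21})$, and Markov's inequality bounds the probability of failing the local conditions.

These conditions have range $\Lambda$. Thus, w.o.p., they fail at no more than $\Lambda L^K$ cells in any square of side $L^{2K}$. This gives item 1 and the claim on typical cells. ∎

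Call a cycle *small* if its diameter is at most $\rho_0$, where $\rho_0\lesssim1$ is fixed in Section 3.5. In the first frame no cycle is called small. The next bound holds whatever happens in the cells that are not kept.

**Lemma 3.4.** *W.o.p., the hubs of each cell are touched by $\lesssim\beta^{0.96}$ small cycles.*

*Proof.* Condition on the background and put $n=\beta^{0.1}$. Starting from an active segment of a kept family, explore three things:

- its cluster of flips;
- its true path through $n$ segments;
- a tree, in which the children of a free segment are the far ends of the first three flips on its stretch of intensity $L/10$.

Grow the tree breadth first, stopping at $2n$ segments or $L$ generations. A *collision* is a flip leading within $3n$ background steps of a segment seen earlier.

Do this successively from $L^{K+1}$ starting segments. At each turn, all but $\lesssim\beta^{1/2}$ choices are free and more than $3n$ steps from all segments seen. For these, a collision or a non-free tree vertex has probability $\lesssim n(n^2+\beta^{1/2})/\beta$. A fresh stretch has fewer than three flips with probability at most $\beta^{-0.08}$. So, with probability at least $1-\beta^{-0.05}$, there is no collision and the tree contains a binary subtree until it reaches $2n$ segments. By factorial moments, w.o.p. at most $\beta^{0.96}$ segments per family fail this test.

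Without collisions, a true cycle closing within $n$ segments must run through the whole of each background cycle it enters. It then contains the whole tree, which is impossible. Thus a cycle touching a hub either meets more than $n$ segments, or passes through the first arc of a failing hub nearby, or lies inside a cluster containing a circuit of flips. The last case is also a failure. There are $\lesssim\beta/n$ small cycles of the first kind near a cell. ∎

### 3.4. Regular networks

Let $\mathsf K$ be the kernel induced on the hubs with $\lambda$ set to $0$, and $\mathsf K^\lambda\le\mathsf K$ the kernel with killing. For a signed kernel $Q$, let $J(Q)=\sum Q(u,w)[u,w]$, a weighted sum of directed straight segments. We write $J=\partial\Psi$ if $\int_Jf\,d\varphi=\int\Psi\,df\wedge d\varphi$. For a closed polygon, $\Psi$ is the winding number.

Put $\mathcal E_D(h)=\sum_{u\in D}\sum_w\mathsf K(u,w)(h(u)-h(w))^2$. A network is *regular* if it satisfies the following.

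- **(R1)** Each ball of radius $\rho$ has $\gtrsim\beta$ and $\lesssim\beta$ hubs. From any arc, either chain has negligible probability of travelling distance $\rho$ without meeting a hub.
- **(R2)** For $B=B(x,r)$ with $r\lesssim1$, we have $\beta^{-1}\sum_{u,w\in B}(h(u)-h(w))^2\lesssim\mathcal E_{B(x,r')}(h)$ for some $r'\lesssim1$.
- **(R3)** All entries of $\mathsf K^n$ are $\lesssim1/\beta$ for some $n\lesssim1$.
- **(R4)** The row and column deficits of $\mathsf K$ total $\lesssim1$. Also $J(\mathsf K)+\chi=\partial\Psi$, where $|\Psi|\lesssim\beta$ and $\chi$ is a sum of segments of total weight $\lesssim1$.

The *reference network* $N_*$ is $N_0$ with the small unpinned cycles removed. In the first frame it is the full network, so $\mathsf K_*$ is the heat kernel and $\Psi_*=0$.

Represent a removed path by the polygon through the hubs it meets, closed by a chord if it is open. The *winding* of a family of paths is the supremum of the sum of their absolute winding numbers.

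**Lemma 3.5.** *W.o.p. the following holds. Suppose the small removed cycles touch at most $\beta^{0.97}$ hubs per cell. Remove further paths, of which $\lesssim1$ are open. Suppose they touch at most $k=\beta^{0.01}$ further hubs per cell and have winding at most $\beta^{0.35}$. Then the network is regular.*

*Moreover, extend $\mathsf K$ by the identity on the lost hubs. Then $Q=\mathsf K-\mathsf K_*$ has absolute mass at most $A$ per cell, and $|\Psi-\Psi_*|\le A$. Here $A=\beta^{0.6}$ in the first frame and $A=\beta^{0.36}$ otherwise.*

*Proof for the first frame.* W.o.p. each particle makes $\lesssim1$ jumps per unit time and moves $\lesssim1$ cells in a period. Also, any two particles spend time $\lesssim1$ within lattice distance $3$.

The chain is a random walk among revealed particles, of which $\lesssim k$ are within distance $\rho$. Except for a time $\lesssim k^2$ these are isolated points. Functions then extend across them with bounded loss of Dirichlet energy, so Nash's inequality holds.

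The walk stopped at distance $\rho$ therefore has transition probabilities $\lesssim k^2/(1+t)$ at time $t$, and $\lesssim1/\beta$ after a period. Its suppressed and forced jumps have expected number $\lesssim k^3$. Its other jumps are those of a free walk, so (R1) follows by iteration. By Duhamel's formula, each row differs from the heat kernel in $\ell^1$ by
$$\lesssim\int_0^\beta\frac{k^3\,dt}{(1+t)\sqrt{1+\beta-t}}\lesssim k^3\beta^{-1/2}.$$
Hence two hubs in adjacent cells have $c\beta$ common successors with weights at least $c/\beta$. This gives (R2), and we already have (R3) and the mass bound.

For the potential, reveal the trajectories one at a time, retaining each as a deterministic row. Each step changes $J$ by a closed chain of diameter $\lesssim1$ and mass $\lesssim k^3\sqrt\beta$. Only $\lesssim k$ steps affect a given point. Finally, subtract the removed polygons.

*Proof for the other frames.* Write $\mathsf K=FW$. Here $F$ leads from the start of a hub to the end of a hub, and the partial permutation $W$ follows $\omega$ to the next hub. The flip intensities give
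$$\tfrac12\le F(u,u)\le1-1/\Lambda,\qquad F(u,w)\le2/\beta\quad(u\ne w),$$
and $F(u,w)\ge1/(\Lambda\beta)$ for partners. These bounds and Lemma 3.3 give (R1) and (R3).

Deleting $j$ vertices lowers the spectral gap of a graph by at most $j$ [7]. Each kept family thus retains half its gap and half its overlaps, even without the $\lesssim1$ hubs where $W$ is undefined. For partners $u,w$, compare both $h(u)$ and $h(w)$ with $h(Ww)$. This yields (R2).

For $N_0$, the chain $J(\mathsf K)$ is a boundary, since the total displacement of all particles is zero and cycles without hubs are contractible. Normalize its potential $\Psi_0$ to have spatial mean zero. Resample all variables in one cell. This changes $J$ by a closed chain of diameter $\lesssim1$ and mass $\lesssim\beta$. In typical surroundings the bounds are $\Lambda$ and $\Lambda\beta$, apart from mass $\beta^{-5}$. So $\Psi_0$ changes only locally, up to a constant $\lesssim\beta M^{-20}$.

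By the $L^q$ Efron–Stein inequality [5], w.o.p. $\Psi_0$ is within $1$ of a function of the variables within distance $\rho$. That function has second moment at most $\Lambda\beta^2$. It is $\lesssim\beta$ w.o.p., because it differs by $\lesssim\beta$ from its independent translate at distance $3\rho$.

Now remove paths touching $j$ hubs per cell. Each unrevealed switch carries equal flux in both directions. Hence $J(\mathsf K)-J(W)$ is a sum of local closed polygons, formed by the paths defining $F$ and their chords. Before and after the removal, these paths can be coupled to agree except for mass $\lesssim j$ per cell.

The true paths use each edge of the old $W$ once, and each flip once in each direction. So the old $J(W)$ equals the new one, plus the removed polygons, plus $\lesssim j$ local closed polygons per cell, up to chords. The potential therefore changes by $\lesssim j$ plus the winding.

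Apply this first to the small cycles, whose winding is $\lesssim\beta^{0.97}$, and then to the other paths. ∎

Let $\bar f$ be a smooth interpolation of the averages of $f$ over the hubs of the nearest kept families, or of the cells in the first frame. If $J(Q)+\chi=\partial\Psi$, then for Lipschitz $\varphi$,
$$\Bigl|\sum Q(u,w)f(u)(\varphi(w)-\varphi(u))\Bigr|\le\sum|Q(u,w)|\int_{[u,w]}|f(u)-\bar f|\,|d\varphi|+\int|\Psi||\nabla\bar f||\nabla\varphi|+\Bigl|\int_\chi\bar f\,d\varphi\Bigr|.\tag{3.3}$$

**Lemma 3.6.** *Let the network be regular and $\lambda_*M^{-4}\le\lambda\le\Lambda\lambda_*$. Then $G(e,b)\lesssim1/\beta$ for arcs at distance at least $\rho$, and for $e=u^+$, $b=w^-$ at any distance in the first frame. The sum of $G(e,\cdot)$ over the hubs of a cell is $\lesssim1$. With probability at least $3/4$, the chain travels $\lesssim\ell$ before it is killed.*

*Proof.* Reduce the killing to $\nu$ per hub step, where $\ell^{-2}\lesssim\nu\le\ell^{-2}/4$. In the later frames, apply it only to steps without flips. This gives $\tilde{\mathsf K}\ge\max(\mathsf K^\lambda,\mathsf K/2)$.

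By (R2) and the planar Sobolev inequality, which costs a factor $\log(1/\nu)$, local averages of $|h|$ have square $\lesssim\beta^{-1}\langle h,(I-\tilde{\mathsf K})h\rangle$. Hence $\langle f,\tilde Gf'\rangle\lesssim1/\beta$ whenever $f,f'$ are $\lesssim1/\beta$ and supported in balls of radius $\lesssim1$. With (R1) and (R3), this gives the bounds on $G$.

For the displacement we follow Nash. Let $g=\tilde G(u,\cdot)$, so that $\sum g\le1/\nu$. Test its equation against $\log(1+g/t)$ with $t=M^{-100}$. Convexity and double substochasticity give $\mathcal E(\sqrt{g+t})\lesssim1$. By (R2) and Cauchy–Schwarz,
$$\sum_x\beta^{-1}\sum_{w,w'\in B(x,\rho)}|g(w)-g(w')|\lesssim\nu^{-1/2}.$$
Apply (3.3) with $f=g$ and $\varphi=\min(|\cdot-u|,r)$. The final displacement $X$ satisfies $\mathbb E\min(|X|,r)\lesssim\ell+r/\beta$, from every starting point. The strong Markov property at the exit time finishes the proof. ∎

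### 3.5. Bounds on the removed cycles

Couple the pins monotonically in $\lambda$.

**Lemma 3.7.** *For $\lambda$ as in Lemma 3.6, the following hold w.o.p.*

1. *Every piece has diameter $\lesssim\ell$.*
2. *After any exploration of $\lesssim1$ strands, Lemma 3.5 applies. The removed paths, other than small cycles, occupy a fraction $\lesssim1/\beta$ of the vertices in each square of side at least $\beta$.*
3. *If $\lambda\le\lambda_*/M$, two distinct strands have contact $\lesssim1/\lambda$.*

*Proof.* Start at a density where every hub contains a pin: $1$ in the first frame, and $\lambda_*L^{K+300}$ otherwise. The proof of Lemma 3.6 covers this density too. By Lemma 3.3, the unpinned cycles are then small and each touches $\lesssim1$ hubs. Halve the density repeatedly; there are $\lesssim1$ stages. At each stage we prove:

- (a) each strand has diameter $\lesssim\ell$;
- (b) each strand touches $\lesssim1$ current hubs per cell, and occupies area $\lesssim1+r^2/\beta$ in each ball of radius $r$;
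- (c) each ball of radius $\ell$ meets $\lesssim1$ cycles that are not small and lose their last pin at the next halving.

A cycle losing its last pin has $\lesssim1$ pins w.o.p. So (b), (c) and Lemma 3.4 give the bounds on touched hubs required by Lemma 3.5.

To bound the winding, compare the polygons through the pins of densities $2^i\lambda$ and $2^{i+1}\lambda$ on a path. By (a), they differ by closed polygons with $\lesssim1$ sides and diameter $\lesssim r=\ell(2^i\lambda)$. The extra pins are independent of the path. By (b), $\lesssim1+\beta/r^2$ of these polygons come near a given point. Stop at $r=\beta^{1/3}$. The remaining polygons have winding at most the number of their edges crossing a ray of length $\lesssim r$. The total is $\lesssim k\beta^{1/3}$.

Thus the earlier stages make the network regular, with a power of $\beta$ to spare. Explore a strand, stopping if the bounds in (b) are exceeded by a factor $\beta^{0.001}$. Until then Lemma 3.6 applies, with constants independent of the stage. Lemma 3.2 and Khasminskii's bound give (b), so w.o.p. we do not stop.

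From any tip, the strand ends within some distance $r\lesssim\ell$ with probability at least $3/4$. It therefore travels $2r$ with probability at most $1/3$. Iteration gives (a).

Choose $\rho_0$ so that, outside the first frame, each cycle in (c) has a strand of diameter at least $2\rho$. Root the cycle at the end $z$ of that strand. Explore $\lesssim1$ strands from $z$. Once one of them is at distance $\rho$ from $z$, it ends at $z$ with probability $\lesssim1/\beta$. In the first frame this holds from the start. The bound persists after $L^{K+1}$ such explorations, and there are $\lesssim\beta$ candidate pins. Factorial moments give (c).

For item 3, reveal one strand and apply Khasminskii's bound to the other. The first has duration $\lesssim\beta/\lambda$, and $G\lesssim1/\beta$ beyond distance $\rho$. The total duration of all arcs within distance $\rho$ is much less than $1/\lambda$. ∎

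### 3.6. The Green function

Fix $\lambda$ in the window. Let $\mu$ be $m(\lambda)$ times the expected number of pins per cell. Let $\varrho$ be the expected number of hubs of $N_*$ per cell, and put $\nu=\mu/\varrho$. Set
$$G_*=(\nu+I-\mathsf K_*)^{-1},\qquad R_\nu=\nu G_*.$$
By Lemma 3.7, $m$ changes by $\lesssim1/\beta$ in the window, so $\ell^{-2}\lesssim\nu\lesssim\ell^{-2}$. Write $\hat G$ for the kernel of $(\mu-\sigma\nabla^2)^{-1}$ on $\mathbb R^2$. Then
$$\mu\int\hat G=1,\qquad\mu\int|x|^2\hat G=\frac{4\sigma}\mu,\qquad\mu\int\hat G^2=\frac1{4\pi\sigma}.\tag{3.4}$$

**Lemma 3.8.** *There is a deterministic $\sigma$, with $\beta\lesssim\sigma\lesssim\beta$, such that with probability at least $1-\beta^{-100}$,*
$$|G_*(u,w)-\hat G(u-w)|\le\beta^{-10}$$
*for all hubs within $2\beta\ell$ of the origin and at distance at least $\beta^{-6}\ell$. In the first frame, $\sigma=\beta$.*

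*Proof.* For the first frame this is the local limit theorem. Consider the other frames.

*Step 1: Hölder continuity.* Suppose that $|h|\le1$ and $|(I-\mathsf K_*)h|\le s^{-2}$ on a ball $B_s$. We claim that w.o.p., for all such $h$,
$$\operatorname{osc}_{B_r}h\le\beta^{C}(r/s)^\alpha,\qquad\alpha=1/\Lambda,\quad r\ge\beta^2.\tag{3.5}$$

At typical cells, the constants and radii in (R1) and (R2) are at most $\Lambda$, apart from jumps of total mass $\beta^{-5}$. All quantities involved have range $\lesssim1$. So w.o.p., in every square of side at least $\beta^2$, the atypical fraction is at most $\beta^{-1/6}$ and the mean of $\Psi_*^2$ is at most $\Lambda\beta^2$. Averages of the local constants are therefore at most $\Lambda$.

Let $\phi$ be the backward equilibrium potential of $B_r$ in $B_{2r}$. The capacity equals $\frac12\mathcal E(\phi)$. It also equals $\langle\phi,(I-\mathsf K_*)\varphi\rangle$ for a linear cutoff $\varphi$ with the same boundary values. By (3.3), it is at most $(\Lambda\beta\,\mathcal E(\phi))^{1/2}$, hence at most $\Lambda\beta$. Summing $(\mathsf K_*-I)(h-c)^2$ against $\phi$ gives
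$$\mathcal E_{B_r}(h)\le\Lambda\beta\,(\operatorname{osc}_{B_{3r}}h)^2+\beta^C(r/s)^2.$$

Let $E$ be the energy in $B_{6r}\setminus B_r$. Average over square circuits surrounding $B_{3r}$. On one of them, $\bar h$ oscillates by at most $(\Lambda E/\beta)^{1/2}$, and the energy within distance $\rho$ is $\lesssim E/r$. By (R2), the same oscillation bound holds for $h$ near that circuit.

The maximum principle now gives
$$(\operatorname{osc}_{B_{3r}}h)^2\le\Lambda E/\beta+\beta^C(r/s)^2.$$
Consequently $\mathcal E_{B_r}\le(1-1/\Lambda)\mathcal E_{B_{6r}}+\beta^C(r/s)^2$. Iteration proves (3.5). The exponent in $\Lambda$ does not depend on $K$.

*Step 2: concentration.* Let $e_p(x)=e^{ip\cdot x}$ and $h=R_{\nu'}e_p$, where $\nu'=s^{-2}$. Resample a cell $x$, and induce both chains on the common hubs outside $B(x,\rho)$.

The difference of the induced kernels is local and has mass $\lesssim\beta$. Its row and column sums total $\lesssim\beta\nu'$. Let $g$ be the Green function from a hub nearest to the origin, and $h'$ the new solution. The value of $h$ at that hub changes by
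$$\lesssim\beta\operatorname{osc}_xg\,\operatorname{osc}_xh'+\beta\nu'\sup\nolimits_xg.$$
Here the subscript $x$ refers to a ball of radius $\lesssim1$. For the cells next to the origin, first use (3.5) to move to a common hub.

By (R2), $\sum_x(\operatorname{osc}_xg)^2\lesssim1$, and also $\nu'\sum g^2\lesssim1$. Efron–Stein and (3.5) bound the standard deviation by $\beta^Cs^{-\alpha}$.

By stationarity, $R_{\nu'}e_p$ is within $\beta^Cs^{-\alpha}$ of $\hat r(p)e_p$ in normalized mean square. Here $\hat r$ is the characteristic function of the mean law of the endpoint. This law has the symmetries of the square and, by Lemma 3.6, exponential tails on a scale $\lesssim s$. Hence
$$\hat r(p)=1-a|p|^2/\nu'+O\bigl(\beta(s|p|)^3\bigr),\qquad0\le a\lesssim1.$$

*Step 3: identification.* Put $\varepsilon=\beta^{-C'/\alpha}$ with $C'$ large, $\theta=\varepsilon^{100}$, and $\nu'=\nu/\theta$. Fix $K$ so large that $\beta^Cs^{-\alpha}\le\varepsilon^{200}$. The identity
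$$R_\nu=\sum_{j\ge1}\theta(1-\theta)^{j-1}R_{\nu'}^j$$
and $\ell^2$ contractivity show that $R_\nu e_p$ is within $\varepsilon^{40}$ of $e_p/(1+a|p|^2/\nu)$, for $|p|\le\varepsilon^{-2}/\ell$.

By Lemma 3.6, the endpoint cannot concentrate on narrow strips. Taking $|p|=1/\ell$ therefore gives $a\gtrsim1$. Set $\sigma=\varrho a$.

Fourier synthesis gives the claim for $G_*(u,\cdot)$ averaged against a smooth bump of radius $\varepsilon\ell$. The hub density under the bump concentrates around $\varrho$, by finite range. Estimate (3.5) removes the averaging, and Chebyshev's inequality on a net gives uniformity. ∎

Call the event of Lemma 3.8 $\mathcal G$. It is determined by $N_*$. Put $\eta=\beta^{-0.3}$ in the first frame and $\eta=\beta^{-0.6}$ otherwise.

**Lemma 3.9.** *On $\mathcal G$, w.o.p., the following holds after any exploration of $\lesssim1$ strands, provided all small unpinned cycles have been removed. Let $e,b$ be arcs within $\beta\ell$ of the origin, at distance at least $\beta^{-5}\ell$, and not on closed paths without hubs. Then*
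$$G(e,b)\le\hat G(e-b)+\eta/\beta.$$
*If there is no sink within $\rho$ of $e$ and no source within $\rho$ of $b$, then also $G(e,b)\ge\hat G(e-b)-\eta/\beta$.*

*In the absence of sinks near $e$, the final displacement of the chain from $e$, rounded to mesh $\beta^{-5}\ell$, is within $\eta$ of the law $\mu\hat G$ in total variation. Its mean is at most $\eta\ell$, and its second moment is $(1+O(\eta))4\sigma/\mu$. The same holds backwards.*

*Proof.* By (R1) and (R3), $G(e,b)=\langle f,Gf'\rangle$ for locally supported $f,f'\lesssim1/\beta$. Their masses are at most $1$, and are $1-O(\beta^{-10})$ in the absence of nearby sinks or sources. Put $g=fG$ and $h=G_*f'$, and extend $g$ to the lost hubs by nearby values. Then
$$\langle f,Gf'\rangle-\langle f,G_*f'\rangle=\langle g,Qh\rangle+\langle g,(\nu-\mathsf K+\mathsf K^\lambda)h\rangle.\tag{3.6}$$

Both $g$ and $h$ have supremum and energy $\lesssim1/\beta$. Iterate their equations $n$ times and use (R2) and (R3). Away from $\lesssim1$ exceptional places, their local oscillations are $\lesssim(\text{local energy}/\beta)^{1/2}$, up to a killing error $\lesssim\beta\nu\sup_x$. Hence, for both functions,
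$$\sum_x\operatorname{osc}_x^2\lesssim\beta^{-2},\qquad\sum_x\sup\nolimits_x\lesssim\frac1{\beta\nu}.$$

Apply (3.3) with $\varphi=\bar h$. For the remainder $h-\bar h$, move the difference onto $g$, using that the row and column sums of $Q$ total $\lesssim1$.

A chord contributes $\lesssim\beta^{-2}$. Indeed, replace it by the average of the two-sided detours through a point in a disc of comparable size. The enclosed winding is bounded, and the averaged flow has logarithmic energy. Altogether, $|\langle g,Qh\rangle|\lesssim A/\beta^2$.

For the last term of (3.6), use squares of side $\beta^2$. The total killing in a square is $\lambda$ times the number of vertices on paths through hubs, up to boundary terms. By Lemma 3.7, these are the vertices outside small cycles, up to a fraction $\lesssim1/\beta$. Finite range gives density $m(\lambda)+O(\beta^{-0.9})$ for the latter, and relative precision $\beta^{-0.9}$ for the hub density. Thus both killing terms have density $\mu(1+O(\beta^{-0.9}))$. Their difference contributes $\lesssim\beta^{-1.9}+\beta^C/\ell$.

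This proves the bounds on $G$. Summing them against the killing gives the endpoint law, whose tails are controlled by Lemma 3.6. ∎

From now on we work on $\mathcal G$. By Lemma 3.7, its complement does not affect the estimates below.

### 3.7. Derivation of the flow

**The equations for $m$ and $\kappa$.** Put cuts at $A$, and explore from each until it reaches a distance $\rho>\rho_0$. If all succeed, no small cycle meets $A$, so Lemma 3.9 applies. This has probability $m_A+O(\beta^{-0.9})$.

Taking $|A|=1$ and using (3.4), we obtain $\Sigma=(1+o(1))\sigma$. In the first frame, Lemma 3.6 gives $1-m_A\lesssim1/\beta$. This proves the estimates in Proposition 3.1(a).

By Russo's formula, $\lambda m_A'$ is the expected number of pivotal pins. A pin is pivotal when all strands from $A$ end at pins, one of them ends at this pin, and the following strand ends in $A$.

Reveal the other strands first. The endpoint $X$ then has approximately the law $\mu\hat G$. The following strand ends in $A$ with probability $|A|\hat G(X)+O(\eta/\beta)$. There are $|A|$ choices of strand, so
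$$\lambda m_A'=\frac{(|A|^2+o(1))\,m_A}{4\pi\sigma}.$$

**The equation for $\Sigma$.** Here $\eta=\beta^{-0.6}$. Cut at the origin $z$. Let $X$ be the displacement of the strand leaving $z$, and $Y$ that of the strand arriving there. Adding a pin at $z$ changes the sum of squared displacements by $-2X\cdot Y$. Hence
$$\lambda\Sigma'=-\frac\mu{2m}\,\mathbb E[X\cdot Y].\tag{3.7}$$

Let $\tau_0$ be the time at which the exploration reaches distance $\rho$. Strands ending earlier contribute $o(\ell^2/\beta)$. After $\tau_0$, reveal only the variable directly in front of the tip. Lemma 3.9 remains available by averaging over the peeling.

Let $Z$ be the event that the strand returns to $z$. Let $X_t,Y_t,q_t$ be the conditional expectations of $X,Y,1_Z$. Then $X_t$ is within $O(\eta\ell)$ of the tip. When the tip is near $z$, this follows by stopping at distance $\rho$. Likewise $|Y_{\tau_0}|=O(\eta\ell)$. Since $\eta^2=\beta^{-1.2}$,
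$$\mathbb E[X\cdot Y]=\mathbb E\sum_{t\ge\tau_0}dX_t\cdot dY_t+o(\ell^2/\beta).$$

Suppose the tip meets a switch whose other incoming arc is $b$. Let $B$ be the event that $b$ lies on a different strand, and let $\xi$ be the conditional mean start of that strand given $B$.

Run the backward chain from $z^-$. Its probability of reaching this switch does not depend on the state of the switch. Having reached it, the chain ends either at the tip or at a pin of mean position $\xi$. Therefore
$$dY_t=\xi\,dq_t.\tag{3.8}$$
When a pin variable is revealed, (3.8) holds with $\xi$ the position of the tip.

Stop the backward chain from $b$ at distance $\rho$ and apply Lemma 3.9. This shows that $\xi$ is within $O(\eta\ell)$ of the tip, up to $M^{11}/\mathbb P_t(B)$ times the conditional probability of the negligible exceptional event.

We check that small denominators do no harm. Let $\gamma_0,\gamma_1$ be the probabilities of returning to $b$ from the two outgoing arcs, and $p_0,p_1$ the prior probabilities of sending the tip to them. The posterior weights are proportional to $p_0(1-\gamma_1)$ and $p_1(1-\gamma_0)$. If $S$ is their sum, then $\mathbb P_t(B)=(1-\gamma_0-\gamma_1)/S$. The two endpoint laws differ by at most $1-\gamma_0-\gamma_1$. Hence
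$$\mathbb E_t|dX_t||dq_t|\le M^{11}p_0p_1\,\mathbb P_t(B)^2.$$
The sum of $p_0p_1$ over all unrevealed switches is $M^{O(1)}$, so the exceptional contribution is negligible.

Fefferman's and Davis's inequalities [8] give
$$\mathbb E\sum|dX_t||dq_t|\le C\|X\|_{\rm BMO}\,\mathbb E\sup q_t.$$
The first factor is $\lesssim\ell$. The second is $\lesssim1/\beta$, by Doob's inequality and $q_{\tau_0}\lesssim1/\beta$.

Put $r=\beta^{-0.1}\ell$. Let $\tau_{j+1}$ be the first time at which the strand ends, or at which the tip is at least $r$ from its position $x_j$ at $\tau_j$ and at least $\eta\ell$ from $z$. Replacing $\xi$ by $X_{\tau_j}$ during step $j$ costs $\lesssim r\ell/\beta$. On $Z$ the final value of $X_t$ is $0$. Hence
$$\begin{aligned}\mathbb E[X\cdot Y]&=\mathbb E\Bigl[1_Z\sum_jX_{\tau_j}\cdot(X_{\tau_{j+1}}-X_{\tau_j})\Bigr]+o(\ell^2/\beta)\\&=-\frac{1+o(1)}2\,r^2\,\mathbb E\sum_{j\ge1}\hat G(x_j)+o(\ell^2/\beta),\end{aligned}$$
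where the sums run over the steps that are begun.

At the beginning of each step, the conditional variance of $X$ is $(1+O(\eta))4\sigma/\mu$. At the end of the strand it is $0$. Its expected decrease in one step is the expected squared increment of $X_t$. Since $r^2$ exceeds $\eta\ell^2$ by a power of $\beta$,
$$r^2=(1+o(1))\,\frac{4\sigma}\mu\,\mathbb P_{\tau_j}(\text{the strand ends in step }j).$$
Substituting, and using (3.4),
$$\mathbb E[X\cdot Y]=-(1+o(1))\,\frac{2\sigma}\mu\cdot m\cdot\mu\int\hat G^2=-(1+o(1))\,\frac m{2\pi\mu}.$$
With (3.7), this completes the proof of (3.2).

### 3.8. The next frame

Let $\lambda=\lambda_*M^{-2}$. We now use the cells of $\lambda$, with $T=\beta/\lambda$. By the preceding section, $m$, $\kappa$ and $\sigma/\beta$ are of order $1$. Thus $\hat G\ge c/\beta$ at bounded distances, and $\hat G\le CL/\beta$ beyond distance $\beta^{-5}$.

We discard the event, of probability $O(\beta^{-30})$, that two pins within distance $\beta$ of the origin are closer than $\beta^{-20}$ to each other. Arcs within $\beta^{-5}$ of a pin or tip have total duration $o(T/\beta^2)$ per cell, and are ignored. They include the pinned closed paths without hubs.

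**The bound (3.1) and (G1).** By (3.2), or Lemma 3.7, $m(\beta\lambda)-m(\lambda/\beta^3)\lesssim1/\beta$. This implies (3.1).

By Lemma 3.9, from any tip the strand travels a large constant distance with probability at most $1/3$. Iteration gives the diameter bound for strands. For unpinned cycles, apply the same argument from cuts placed, one at a time, at the pins of density $\beta\lambda$. Cycles avoiding those pins are covered by Lemma 3.7. The other bounds in (G1) are Chernoff bounds, since a path uses each transposition at most twice.

**Contact in a cell.** Let $\lambda'=\beta^{0.3}\lambda$. Two neighbouring points lie on distinct $\lambda'$-strands with probability at least $\kappa(\lambda)$. This event is w.o.p. determined within distance $\beta^{-0.1}$. By Hoeffding's inequality, such contacts total at least $c\beta T$ in each cell.

A $\lambda$-strand consists of $\lesssim\beta^{0.3}$ of these shorter strands. By Lemma 3.7(3), contacts internal to $\lambda$-strands account for $\lesssim\beta^{0.3}T$ of the total. By Lemma 3.7(2), those involving $\lambda$-unpinned cycles account for $\lesssim T$. So w.o.p.
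$$\text{the contact between distinct strands in each cell is at least }c\beta T.\tag{3.9}$$

Let $\mathcal A_x$ be the set of strands whose contact in $x$ with other strands is at least $T/L^5$. By (G1) and (3.9), $|\mathcal A_x|\ge\beta/L^3$.

**Proof of (G3).** We shall have $\mathcal A_x\subset\mathcal H_x$. Explore consecutive strands, and consider a tip in a cell $x$ at the start of a strand other than the first.

For a switch in $x$, reveal the two paths leaving it. Suppose both reach pins before returning to the switch. Then the strand of the tip enters a given incoming arc with probability at least $c/\beta$, and the other incoming arc lies on a different strand.

Sum over switches and use (3.9). The strand has conditional expected contact at least $cT$ in $x$ with other strands. It therefore belongs to $\mathcal A_x$ with conditional probability at least $c/L^2$. The probability of $L^5$ consecutive failures is at most $e^{-cL^3}$.

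**Common partners.** Let $\mathcal A$ be the union of $\mathcal A_y$ over $y=x$ and the adjacent cells. We claim that any $I,I'\in\mathcal A$ have at least $\beta/L^9$ common partners.

Reveal $I$ and $I'$. By Lemma 3.7(3), we can choose sets of unexplored arcs adjacent to them in these cells, each of duration comparable to $T/L^5$. They lose only a fraction $o(1)$ when $\lesssim1$ further strands are revealed. Put $t_0=T/(\beta L^5)$.

Call a pin of $x$ *escaping* if its strand travels distance $\beta^{-21}$. This is a local property, so w.o.p. the number of escaping pins is within $\beta^{2/3}$ of its mean, which is of order $\beta$.

Continue such a strand, and let $S,S'$ be its durations in the two chosen sets. Lemma 3.9 gives $\mathbb ES\ge ct_0$. Applying it again at each visit to the first set gives $\mathbb E[SS']\ge ct_0^2$. Khasminskii's bound gives $S,S'\le L^4t_0$, except with probability $e^{-cL^2}$. Therefore
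$$\mathbb P\bigl(S,S'\ge t_0/L^5\bigr)\ge c/L^8.$$
On this event the strand is a partner of both $I$ and $I'$.

Take $j=L^{10}$ pins. First reveal whether they escape, and then continue them in turn. The $j$-th factorial moment of the number of escaping pins that fail is at most $(1-cL^{-8})^j$ times that of the number of escaping pins. Negligible events remain negligible in this moment, since $K$ is large. Markov's inequality and a union bound over $I,I'$ prove the claim, with failure probability $e^{-cL^2}$.

**Proof of (G2).** Let $\mathcal H_x=\mathcal A\cup\mathcal B$, where $\mathcal B$ consists of the strands with at least $\beta/L^{50}$ partners in $\mathcal A$. By (G1), at most $n=L^5\beta$ strands are involved, and the rule may be truncated to range $L^3$. Adjacent families share $\mathcal A_x$.

Let $h$ have mean zero on $\mathcal A$, and let $D(h)$ be its Dirichlet form on the partner graph of $\mathcal H_x$. Sum $(h_I-h_{I'})^2$ over pairs in $\mathcal A$ and their common partners. Separating partners inside and outside $\mathcal B$ gives
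$$\frac{2\beta|\mathcal A|}{L^9}\sum_{\mathcal A}h^2\le8nD(h)+\frac{4n\beta}{L^{50}}\sum_{\mathcal A}h^2.$$
Thus $\sum_{\mathcal A}h^2\le CL^{17}D(h)/\beta$. Comparing each member of $\mathcal B$ with its partners in $\mathcal A$ gives $\sum_{\mathcal B}h^2\le L^{75}D(h)/\beta$. This is the required spectral gap.

Hence $\lambda$ is good, and Proposition 3.1 is proved. ∎

### 3.9. Proof of Theorem 2.1

Fix $s<1$ and put $c_0=(1-s)^4/10$. Apply Proposition 3.1 with $\lambda_*=1,M^{-2},M^{-4},\dots$. Consecutive windows meet at their endpoints. By Lemma 3.7, all pieces are w.o.p. much smaller than either torus. So $\Sigma$ changes negligibly when the torus changes, and $m$ and $\kappa$ agree with their values on $\mathbb Z^2$ up to negligible errors.

Put $t=\log(1/\lambda)/(4\pi\beta)$. Integrating (3.2) gives
$$\Sigma/\beta=1-t+o(1),\qquad m=1-t+o(1),\qquad\kappa=(1-t)^4+o(1),$$
as long as $t\le s$ and the induction has not stopped. These values satisfy the hypotheses of Proposition 3.1(b), so the induction reaches $t=s$.

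Since $m(\lambda)=\mathbb E[1-(1-\lambda)^{|C|-1}]$, comparison with nearby values of $s$ yields
$$\mathbb P\bigl(|C|>e^{4\pi\beta s}\bigr)\to1-s,\qquad0<s<1.$$
Letting $s\uparrow1$ gives the uniform limit, and shows that $\mathbb P(|C|=\infty)\to0$.

Always $(1+\operatorname{diam}C)^2\ge|C|$. Conversely, let $s<s'<1$ and $\lambda=e^{-4\pi\beta s'}$. With probability tending to $1$, the first $e^{4\pi\beta s}$ vertices of the orbit contain no pin. By Lemma 3.7, this part of the orbit then has diameter $\lesssim\sqrt\beta\,e^{2\pi\beta s'}$ in lattice units. Letting $s'\downarrow s$ gives the joint limit. ∎

*Proof of Corollary 2.2.* If $as<1$, the last estimate shows that the first $N^a$ steps of the orbit stay within distance $o(\sqrt N)$, with probability tending to $1$. They can therefore be coupled on the torus and in the plane, and Theorem 2.1 applies. The case $as\ge1$ follows by monotonicity in $a$. ∎
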